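# Gaussian Detection Thresholds Are Sharp Unless a Quadratic Detector Works

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study static and sequential detection of a signal from an arbitrary set in Gaussian noise. Any test that beats guessing by a margin $\epsilon$ can be converted into a test with both error probabilities at most $\epsilon$, at the price of a factor $1+\delta$ in amplitude. The only exceptions are signals to which one fixed quadratic detector is already sensitive. The bounds are dimension-free, and their dependence on $\epsilon$ and $\delta$ is optimal up to a constant in the exponent. For sets with a transitive symmetry group this gives a complete criterion: the minimax risk falls from 1 to 0 within a factor $1+o(1)$ if and only if the best quadratic detector misses the minimax rate.

## 1 Introduction

Solved Gaussian detection problems show two kinds of behavior. For dense alternatives, a quadratic statistic is optimal and the risk decreases gradually with the amplitude [12]. For sparse vectors, submatrices, clusters and spiked tensors, the risk jumps at a *detection boundary* [3, 5, 8, 11, 13]. Such boundaries are usually established one model at a time, by matching the constants in upper and lower bounds. Results for general signal sets [1, 2] concern the order of the critical amplitude. This paper identifies what separates the two behaviors, without computing any boundary.

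### 1.1 Outline

**Illustrating problem.** Let $T\subset\mathbf R^n$ be the orbit of a unit vector under a compact group of isometries. We observe $y=\theta+g$, with $g\sim\mathcal N(0,I)$, and test $\theta=0$ against $\theta\in rT$. Let $r(\alpha)$ be the amplitude at which the minimax sum of error probabilities reaches $\alpha$. Put
$$\sigma=\|\mathbf E\,uu^T\|_F,\qquad u\text{ uniform on }T.$$
The best quadratic detector works at amplitudes of order $\sigma^{-1/2}$. We prove that, along any sequence of such problems,
$$\frac{r(\alpha)}{r(1-\alpha)}\to1\ \text{ for all }\alpha\in(0,1/2)
\quad\Longleftrightarrow\quad r(1/2)=o(\sigma^{-1/2}).$$

**Paper's scope.** The main result, Proposition 3.1, needs no symmetry, convexity or moment assumption. It has three further consequences:

- a version for dynamic tests, valid for all deadlines at once (Corollary 3.1);
- a bound on the width of the transition for every group-invariant set (Proposition 4.1);
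- a version for tests of polynomial size (Section 4.2).

A refinement shows that spiked tensors of order at least four have a transition window of bounded additive width.

**Comments.** Cao, Guigues, Juditsky, Nemirovski and Xie [6] build change detection procedures from affine and quadratic detectors and prove near-optimality in the affine case. The results below give quadratic detectors an intrinsic role. On every signal, either a quadratic detector matches a given test within a constant factor in amplitude, or reliability can be bought almost for free.

The models for these statements are the sharp threshold theorems of Friedgut and Kalai [10] and Friedgut [9]. An analogue for dilations of a fixed symmetric convex set appears in [7]. Those results concern one given event, whereas here a new test must be constructed.

The closest work is by Nagda and Wein [16]. They pass from weak to strong detection in additive Gaussian models satisfying two additional hypotheses, with the low-degree likelihood ratio as benchmark. The residual test and the amplification stage below are in the same spirit. What is new here is the reduction to a single quadratic form, the absence of hypotheses on the signals, and the optimal exponent. Expressing polynomial tests through overlap moments is standard [14].

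Throughout, the noise covariance is known and the only nuisance is zero. General nuisance sets are not treated, and the results do not locate the threshold.

### 1.2 Terminology and notation

1. $C,c$ denote positive absolute constants that may change between occurrences. The letters $g,\zeta$ denote independent standard Gaussian vectors.

2. $\|\cdot\|_F$ is the Euclidean norm of a matrix or tensor, and $\|Z\|_q=(\mathbf E|Z|^q)^{1/q}$. If $w,w'$ are independent and identically distributed, then
$$\|\mathbf E\,w^{\otimes j}\|_F^2=\mathbf E\langle w,w'\rangle^j.\tag{1.1}$$

3. A *test* is a Borel function $\phi:\mathbf R^n\to[0,1]$, giving the probability of the signal conclusion. $\mathbf E_\theta$ is expectation under $\mathcal N(\theta,I)$. The *advantage* of $\phi$ at $\theta$ is $\mathbf E_\theta\phi-\mathbf E_0\phi$.

4. $\mathcal H=\{H\succeq0:\|H\|_F\le1\}$. The *quadratic detector* of $H\in\mathcal H$ is $Q_H(y)=y^THy-\operatorname{Tr}H$. Its null variance is at most 2, and $\mathbf E_\theta Q_H=\theta^TH\theta$.

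Proofs are collected in the appendix.

## 2 Dynamic change detection: preliminaries

Consider the observation scheme of [6, Section 2], with Gaussian noise of known covariance. Unknown initial conditions are projected out, as in the examples of [6]. After orthogonalizing the observations in their order of arrival, we may assume that at time $t=1,\dots,d$ we see $y^t$, the first $\nu_t$ coordinates of
$$y=\theta+g\in\mathbf R^n,\qquad n=\nu_d.$$
Here $\theta$ is a linear image of the input. Let $\theta^t$ be $\theta$ with all later coordinates set to zero.

**Lemma 2.1.**

(i) *A dynamic test with false alarm probability $\alpha$ yields a test $\phi$ with $\mathbf E_0\phi=\alpha$ and $\mathbf E_{\theta^t}\phi\ge\operatorname{Prob}_\theta\{\text{alarm by time }t\}$ for all $\theta,t$.*

(ii) *A test $\phi$ yields a dynamic test with false alarm probability at most $2\mathbf E_0\phi$ and $\operatorname{Prob}_\theta\{\text{no alarm by time }t\}\le2\mathbf E_{\theta^t}(1-\phi)$ for all $\theta,t$.*

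It therefore suffices to work with static tests.

## 3 From weak to reliable detection

### 3.1 Setup

We are given a test $\phi$ and numbers $\epsilon,\delta\in(0,1/2)$. With a sufficiently large absolute constant $C_0$, put
$$\rho=(1+\delta)^{-1/2},\qquad m=\lceil C_0\delta^{-2}\ln(1/\epsilon)\rceil,\qquad \beta=e^{-\delta m/2}.\tag{3.1}$$
Then $1-\rho\ge\delta/3$, $\rho^{2m}\le\beta$ and $\sqrt\beta\le\epsilon/4$.

A *noisy copy* of $y$ is $\rho y+\sqrt{1-\rho^2}\,\zeta$. If $y\sim\mathcal N(w,I)$, its noisy copy is $\mathcal N(\rho w,I)$. Define
$$\psi(y)=\mathbf E_\zeta\,\phi\big(\rho y+\sqrt{1-\rho^2}\,\zeta\big),$$
and let $p$ be the part of degree at most $m$ in the Hermite expansion of $\psi$. Smoothing multiplies the component of degree $j$ by $\rho^j$, so
$$\mathbf E_0p^2\le1,\qquad\mathbf E_0(\psi-p)^2\le\beta.\tag{3.2}$$

### 3.2 Construction

#### 3.2.1 Outline

A signal that moves $\psi$ must move either the residual $\psi-p$ or the polynomial $p$.

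The residual is almost zero under the null, so moving it produces an event of very small null probability. A signal that moves $p$ is visible to a quadratic form, or else makes a fixed form of degree $4m$ extremely large. The latter also produces an event of very small null probability.

Looking for these events in many noisy copies of the data raises the power to $1-\epsilon$.

#### 3.2.2 Implementation: preliminaries

Let $D(w)=\mathbf E|p(w+g)-p(g)|$.

**Lemma 3.1.** *Suppose $|\mathbf E_\theta\phi-\mathbf E_0\phi|\ge\epsilon$, and let $w=\theta/\rho$. If $D(w)<\epsilon/2$, then*
$$\operatorname{Prob}_w\{|\psi-p|\ge\epsilon/8\}\ge\epsilon/8.$$

**Lemma 3.2.** *Let $w,w'$ be independent copies of a bounded random vector, and let $Z=\langle w,w'\rangle$. Then*
$$\mathbf E\,D(w)\le\sum_{j=1}^m\frac{(m\|Z\|_{2j})^{j/2}}{j!}.$$

Set
$$\eta_0=(\epsilon/2)^4e^{-128m},\qquad B=(1024m)^{2m}.$$

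**Lemma 3.3.** *There are $H\in\mathcal H$ and a symmetric tensor $A$ of order $4m$, with $\|A\|_F\le1$, such that every $w$ with $D(w)\ge\epsilon/2$ satisfies*
$$w^THw\ge\eta_0/2\qquad\text{or}\qquad\langle A,w^{\otimes4m}\rangle\ge B/2.$$
*If $\phi$ is invariant under a compact group of orthogonal maps, $H$ can be chosen invariant too.*

Let $P(y)=\mathbf E_\zeta\langle A,(y+i\zeta)^{\otimes4m}\rangle$ be the Hermite polynomial whose top-degree part is $\langle A,y^{\otimes4m}\rangle$. It satisfies $\mathbf E_0P^2=(4m)!\,\|A\|_F^2$.

#### 3.2.3 Implementation: construction

The *basic test* fires on data $y$ if either of the following checks fires.

1. Run $\phi$ on $M=\lceil512(m+1)/\epsilon^2\rceil$ independent noisy copies of $y$, and let $\widehat\psi$ be the average outcome. Fire if $|\widehat\psi-p(y)|\ge\epsilon/16$.

2. Draw $s$ uniformly from $[0,1]$. Fire if $\big|P(sy+\sqrt{1-s^2}\,\zeta)\big|\ge8^{-4m}B/2$.

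The final test $\phi_*$ runs the basic test on $J$ independent noisy copies of $y$, where
$$J=\lceil\tau^{-1}\ln(2/\epsilon)\rceil,\qquad\tau=(\epsilon^2/32)^{3/\delta}.$$
It makes the signal conclusion if any run fires.

#### 3.2.4 Characterizing performance

**Proposition 3.1 (main result).** *There is an absolute constant $C_*$ with the following property. Let $\epsilon,\delta\in(0,1/2)$ and $\eta=\epsilon^{C_*/\delta^2}$. For every $n$ and every test $\phi$ on $\mathbf R^n$, the test $\phi_*$ and the matrix $H\in\mathcal H$ constructed above satisfy:*

(i) *$\mathbf E_0\phi_*\le\epsilon$.*

(ii) *For every $\theta$ with $|\mathbf E_\theta\phi-\mathbf E_0\phi|\ge\epsilon$,*
$$\mathbf E_{(1+\delta)\theta}\,\phi_*\ge1-\epsilon\qquad\text{or}\qquad\theta^TH\theta\ge\eta.$$

(iii) *$H$ is invariant under any prescribed compact group of orthogonal maps preserving $\phi$.*

(iv) *Given the coefficients of $p$ and $P$, running $\phi_*$ takes at most $\epsilon^{-C/\delta}$ calls to $\phi$ and $(n+1)^{Cm}$ real arithmetic and sampling operations.*

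Signals in the second alternative of (ii) are handled by $Q_H$ alone.

**Lemma 3.4.** *Let $H\in\mathcal H$, $\eta\in(0,1]$ and $\Theta=\{\theta:\theta^TH\theta\ge\eta\}$.*

(i) *If $\lambda^2\ge C\ln(1/\epsilon)/\eta$, thresholding $Q_H$ tests $0$ against $\lambda\Theta$ with both error probabilities at most $\epsilon$.*

(ii) *Some test depending only on $Q_H$ has advantage at least $\eta^2/128$ on all of $\Theta$.*

Combining Lemma 2.1 with Proposition 3.1, applied with $\epsilon/2$, gives the dynamic version.

**Corollary 3.1.** *Let a dynamic test $\mathcal T$ have false alarm probability $\alpha$, and let $\eta=(\epsilon/2)^{C_*/\delta^2}$. There are $H\in\mathcal H$ and a dynamic test $\mathcal T_*$, with false alarm probability at most $\epsilon$, such that the following holds for all $\theta$ and $t$. If $\mathcal T$ detects $\theta$ by time $t$ with probability at least $\alpha+\epsilon$, and $(\theta^t)^TH\theta^t<\eta$, then $\mathcal T_*$ detects $(1+\delta)\theta$ by time $t$ with probability at least $1-\epsilon$.*

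No factor depending on the horizon or on the number of signal shapes appears.

### 3.3 Near-optimality

**Proposition 3.2.** *There is $c>0$ such that, for all $\epsilon,\delta\in(0,c)$, there are $n$ and a test $\phi$ for which no test $\phi_*$ and matrix $H\in\mathcal H$ satisfy items* (i) *and* (ii) *of Proposition 3.1 with $\eta=\epsilon^{c/\delta^2}$.*

## 4 Sharp thresholds

### 4.1 Setup

Let $T$ be a nonempty set of unit vectors, invariant under a compact group $\mathcal G$ of orthogonal maps. Define
$$\operatorname{Risk}(r)=\inf_\phi\Big[\mathbf E_0\phi+\sup_{u\in T}\mathbf E_{ru}(1-\phi)\Big],\qquad
r(\alpha)=\inf\{r\ge0:\operatorname{Risk}(r)\le\alpha\}.$$
The risk is nonincreasing, because noise can be added. It is 1-Lipschitz, by the total variation bound for Gaussian shifts. It decreases from 1 to 0, so $\operatorname{Risk}(r(\alpha))=\alpha$.

For $R$ Haar distributed on $\mathcal G$, put
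$$\Sigma_u=\mathbf E\,(Ru)(Ru)^T,\qquad\sigma=\sup_{u\in T}\|\Sigma_u\|_F.$$
If $T$ is a single orbit, then $\Sigma_u=\Sigma$ does not depend on $u$, and
$$\sigma=\max_{H\in\mathcal H}\min_{u\in T}u^THu.$$
The maximum is attained at $H=\Sigma/\sigma$. Thus $\sigma^{-1/2}$ is the amplitude at which the best quadratic detector has a mean shift comparable to its noise.

A sequence of problems has a *sharp threshold* if $r(\alpha)/r(1-\alpha)\to1$ for every $\alpha\in(0,1/2)$.

### 4.2 The criterion

**Proposition 4.1.**

(i) *Let $\alpha\in(0,1/2)$ and $q=\sigma\,r(1-\alpha)^2$. If $q\le\alpha^C$, then*
$$\frac{r(\alpha)}{r(1-\alpha)}\le1+C\sqrt{\frac{\ln(1/\alpha)}{\ln(1/q)}}.$$

(ii) *A sequence of single orbits has a sharp threshold if and only if $\sigma\,r(1/2)^2\to0$.*

**Discussion.** The same dichotomy governs efficient tests. Suppose that $\sigma r^2\to0$ and that a Haar element of $\mathcal G$ can be sampled and applied in polynomial time. Take a test of polynomial size with advantage $\epsilon$ on $rT$, and precede it by such a random element. For fixed $\epsilon,\delta$, Proposition 3.1 converts it into a test of polynomial size with both errors at most $\epsilon$ on $(1+\delta)rT$. This statement is nonuniform: no efficient computation of $p$ and $P$ is claimed.

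### 4.3 Refinement: narrower windows

Information on higher overlap moments gives much narrower windows.

**Proposition 4.2.** *Let $T$ be a single orbit, and let $u,u'$ be independent and uniform on $T$. Let $\alpha,\delta\in(0,1/2)$, $\epsilon=\alpha/2$ and $r=r(1-\alpha)$, and take $m$ from (3.1). If*
$$r^2\|\langle u,u'\rangle\|_{2j}\le\frac{\epsilon^2j^2}{200\,m},\qquad1\le j\le m,\tag{4.1}$$
*then $r(\alpha)\le(1+\delta)\,r(1-\alpha)$.*

### 4.4 Illustrations

**Structured sparsity.** Let $T$ be any family of $s$-sparse unit vectors that is invariant under a transitive group of coordinate permutations. Examples are paths or clusters on a discrete torus, and copies of a fixed graph in a complete graph with Gaussian edge weights. Here
$$\|\Sigma_u\|_F^2=\mathbf E\langle u,Ru\rangle^2\le\mathbf E|\langle u,Ru\rangle|\le\|u\|_1^2/n\le s/n.$$
Testing the largest coordinate gives $r(1/2)^2\le Cs\ln n$. Hence, for fixed $\gamma>0$ and $s\le n^{1/3-\gamma}$, every such family has a sharp threshold, with relative width $O(1/\sqrt{\ln n})$.

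**Irreducible symmetry.** If $\mathcal G$ acts irreducibly, then $\Sigma_u=I/n$ and $\sigma=n^{-1/2}$. The threshold is sharp whenever $r(1/2)=o(n^{1/4})$.

**Spiked tensors.** Fix $k\ge4$ and $\alpha\in(0,1/2)$. Let $T=\{v^{\otimes k}\}$, where $v$ ranges over the unit sphere of $\mathbf R^N$ or over $\{\pm N^{-1/2}\}^N$.

Gaussian moment comparison gives $\|\langle u,u'\rangle\|_{2j}\le(2jk/N)^{k/2}$, which is at most $(2jk/N)^2$ when $2jk\le N$. Maximizing $\langle y,v^{\otimes k}\rangle$ over $v$ gives $r(1/2)^2\le C_kN$. So (4.1) holds for $\delta=K/\sqrt N$, once $K=K(k,\alpha)$ and then $N$ are large. Together with the Lipschitz bound, this yields
$$1-2\alpha\le r(\alpha)-r(1-\alpha)\le C_{k,\alpha}.$$

**Changes at an unknown time.** In Corollary 3.1, choose one truncated signal $\theta_a$ for each onset time $a$. Suppose it is supported on steps $a,\dots,a+\ell-1$ and has energy $\|\theta_a\|_2^2\le E$. If $S$ is the set of onsets with $\theta_a^TH\theta_a\ge\eta$, then
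$$|S|\,\eta\le\Big\|\sum_{a\in S}\theta_a\theta_a^T\Big\|_F\le E\sqrt{2\ell|S|}.$$
Thus at most $2\ell E^2/\eta^2$ onsets are exceptional, whatever the horizon and the waveforms. When $d\gg\ell E^2$, weak detection can be made reliable at almost every onset, with the same deadline.

## A Proofs

We use two classical inequalities.

**Pólya's inequality** [17]. If $f$ is a real monic polynomial of degree $k\ge1$ and $a>0$, then $\{s\in\mathbf R:|f(s)|\le a^k\}$ has Lebesgue measure at most $4a$.

**Reverse hypercontractivity** [4, 15]. Let $g'=\rho g+\sqrt{1-\rho^2}\,\zeta$. For Borel functions $f,h:\mathbf R^n\to[0,1]$,
$$\mathbf Ef(g)h(g')\ge\|f(g)\|_{1-\rho}\|h(g)\|_{1-\rho}\ge\big(\mathbf Ef(g)\,\mathbf Eh(g)\big)^{1/(1-\rho)}.\tag{A.1}$$

### A.1 Proof of Lemma 2.1

(i) Let $\phi(y)$ be the probability of an alarm by time $d$. The claim follows because $y^t$ has the same law under $\theta$ and under $\theta^t$.

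(ii) Raise the alarm as soon as $M_t=\mathbf E_0[\phi\mid y^t]\ge1/2$. Doob's inequality bounds the false alarm probability. The coordinates after time $t$ have their null law under $\theta^t$, so $\mathbf E_\theta M_t=\mathbf E_{\theta^t}\phi$. Apply Markov's inequality to $1-M_t$. ∎

### A.2 Proof of Lemma 3.1

Let $F$ be the event $|\psi(w+g)-p(w+g)|\ge\epsilon/8$. We have $\mathbf E_w\psi=\mathbf E_\theta\phi$ and $\mathbf E_0\psi=\mathbf E_0\phi$. Bound $|\psi(w+g)-\psi(g)|$ by 1 on $F$, and by the triangle inequality off $F$. By (3.2),
$$\epsilon\le\mathbf E|\psi(w+g)-\psi(g)|\le\operatorname{Prob}(F)+\epsilon/8+D(w)+\sqrt\beta\le\operatorname{Prob}(F)+7\epsilon/8.\qquad∎$$

### A.3 Proof of Lemma 3.2

Taylor's formula is exact for $p$:
$$p(w+g)-p(g)=\sum_{j=1}^m\frac1{j!}\langle\nabla^jp(g),w^{\otimes j}\rangle.$$
Write $p=\sum_{k\le m}p_k$ in Hermite components. Then
$$\mathbf E\|\nabla^jp(g)\|_F^2=\sum_{k=j}^mk(k-1)\cdots(k-j+1)\,\mathbf E_0p_k^2\le m^j.$$
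Hence $S_j=\mathbf E[\nabla^jp(g)\otimes\nabla^jp(g)]$ has $\|S_j\|_F\le m^j$. For $w$ independent of $g$, identity (1.1) gives
$$\mathbf E\langle\nabla^jp(g),w^{\otimes j}\rangle^2=\langle S_j,\mathbf Ew^{\otimes2j}\rangle\le m^j\|Z\|_{2j}^j.$$
Take square roots, divide by $j!$ and sum. ∎

### A.4 Proof of Lemma 3.3

Let $W=\{w:D(w)\ge\epsilon/2\}$. If $W$ is empty, take $H=0$ and $A=0$.

**1°.** We claim that every finitely supported random vector $w\in W$ satisfies
$$\max\big\{\|\mathbf Ew^{\otimes2}\|_F/\eta_0,\ \|\mathbf Ew^{\otimes4m}\|_F/B\big\}\ge1.\tag{A.2}$$
Otherwise (1.1) gives $\|Z\|_2<\eta_0$ and $\|Z\|_{4m}<1024m$. For $1\le j\le m$, the Cauchy–Schwarz inequality yields
$$\mathbf EZ^{2j}\le\|Z\|_2\,\|Z\|_{4j-2}^{2j-1}\le\eta_0(1024m)^{2j}.$$
Lemma 3.2 then gives
$$\mathbf ED(w)\le\eta_0^{1/4}\sum_{j=1}^m\frac{(32m)^j}{j!}<\eta_0^{1/4}e^{32m}=\epsilon/2,$$
which contradicts $w\in W$.

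**2°.** Equip pairs of symmetric tensors of orders 2 and $4m$ with the maximum of their Frobenius norms. By (A.2), the convex hull of
$$\{(w^{\otimes2}/\eta_0,\ w^{\otimes4m}/B):w\in W\}$$
misses the open unit ball. Separation gives symmetric $H_0$ and $A$, with $\|H_0\|_F+\|A\|_F=1$, such that
$$w^TH_0w/\eta_0+\langle A,w^{\otimes4m}\rangle/B\ge1\qquad\text{for all }w\in W.$$

If $\phi$ is invariant under a compact group, so are $\psi$, $p$, $D$ and $W$. Averaging $(H_0,A)$ over the group then preserves this inequality and does not increase the norms.

Finally, let $H$ be the positive part of $H_0$. For each $w\in W$, one of the two terms is at least $1/2$. ∎

### A.5 Proof of Proposition 3.1

Let $b(y)$ be the probability that the basic test fires on $y$.

**1°. Null behavior.** By Hoeffding's inequality, conditionally on $y$,
$$\operatorname{Prob}\{|\widehat\psi-\psi(y)|\ge\epsilon/32\}\le2e^{-M\epsilon^2/512}\le\beta.\tag{A.3}$$
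By (3.2), the first check therefore fires with null probability at most $\beta+1024\beta/\epsilon^2$.

Under the null, the argument of $P$ in the second check is standard Gaussian. That check fires with probability at most
$$\frac{4\cdot64^{4m}\,(4m)!}{B^2}\le4\Big(\frac{256m}{1024m}\Big)^{4m}\le\beta.$$
Thus $\mathbf E_0\phi_*\le1100J\beta/\epsilon^2$. Here $J\le\epsilon^{-C/\delta}$, with $C$ independent of $C_0$, while $\beta\le\epsilon^{C_0/(2\delta)}$. A sufficiently large $C_0$ gives (i).

**2°. Power of the basic test.** Choose $C_*$ so that $\epsilon^{C_*/\delta^2}\le\eta_0/3$ for all $\epsilon,\delta\in(0,1/2)$. This is possible by (3.1).

Suppose $|\mathbf E_\theta\phi-\mathbf E_0\phi|\ge\epsilon$ and $\theta^TH\theta<\eta$. Then $w=\theta/\rho$ satisfies $w^THw<\eta_0/2$. We claim that
$$\mathbf E_wb\ge\epsilon/16.\tag{A.4}$$

If $D(w)<\epsilon/2$, Lemma 3.1 and (A.3) show that the first check fires with probability at least $(1-\beta)\epsilon/8\ge\epsilon/16$.

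If $D(w)\ge\epsilon/2$, Lemma 3.3 gives $\langle A,w^{\otimes4m}\rangle\ge B/2$. The argument of $P$ has the law of $sw+g$, with $g$ independent of $s$. For each fixed $g$, the polynomial $s\mapsto P(sw+g)$ has degree $4m$ and leading coefficient $\langle A,w^{\otimes4m}\rangle$. By Pólya's inequality with $a=1/8$, its absolute value is at least $8^{-4m}B/2$ on at least half of $[0,1]$. The second check thus fires with probability at least $1/2$, and (A.4) follows.

**3°. Amplification.** Now let $y=(1+\delta)\theta+g=w/\rho+g$. A noisy copy of $y$ is $w+g'$, with $g'$ as in (A.1). Put $v(g)=\mathbf E[b(w+g')\mid g]$ and $S=\{g:v(g)<\tau\}$.

If $\operatorname{Prob}(S)\ge\epsilon/2$, then (A.1) and (A.4) give
$$\tau>\mathbf E[\mathbf 1_S(g)\,b(w+g')]\ge(\epsilon^2/32)^{1/(1-\rho)}\ge\tau,$$
which is impossible. Given $g$, the $J$ runs are independent. Hence
$$\mathbf E_{(1+\delta)\theta}(1-\phi_*)\le\epsilon/2+(1-\tau)^J\le\epsilon.$$
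This proves (ii).

**4°.** Item (iii) is part of Lemma 3.3. For (iv), the test makes $JM\le\epsilon^{-C/\delta}$ calls to $\phi$. It also performs $2J$ evaluations of polynomials with at most $(n+1)^{4m}$ monomials. ∎

### A.6 Proof of Lemma 3.4

Let $h_i\in[0,1]$ be the eigenvalues of $H$. Gaussian integration gives
$$\mathbf E_0e^{Q_H/4}\le e^{1/8},\qquad\mathbf E_0e^{-Q_H}\le e,\qquad
\frac{\mathbf E_\theta e^{-Q_H}}{\mathbf E_0e^{-Q_H}}=e^{-\theta^TH(I+2H)^{-1}\theta}\le e^{-\theta^TH\theta/3}.$$

(i) Use the threshold $4\ln(1/\epsilon)+1/2$ and apply Markov's inequality under each hypothesis.

(ii) Let $X=e^{-Q_H}/\mathbf E_0e^{-Q_H}$. Then $\mathbf E_0X=1$ and
$$\mathbf E_0X^2=\prod_i\frac{1+2h_i}{\sqrt{1+4h_i}}\le e^2.$$
On $\Theta$ we have $\mathbf E_\theta X\le e^{-\eta/3}\le1-\eta/4$. Put $K=16/\eta$. Since $(x-K)_+\le x^2/(4K)$, we get $\mathbf E_0\min(X,K)\ge1-\eta/8$. The test $1-\min(X,K)/K$ therefore has advantage at least $\eta^2/128$. ∎

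### A.7 Proof of Proposition 3.2

Let $\bar\Phi$ be the standard normal tail function, and let $\epsilon,\delta$ be sufficiently small. Put
$$L=\ln(1/\epsilon),\qquad b=\frac{\sqrt L}{4\delta},\qquad k=\lfloor1/\bar\Phi(b)\rfloor,\qquad n=2k.$$
Take $\phi=\mathbf 1\{\max_iy_i\ge b+1\}$ and $\theta_i=(b+1)e_i$. Then $\mathbf E_0\phi\le2e^{-b}\le1/4$ and $\mathbf E_{\theta_i}\phi\ge1/2$, so the advantage at each $\theta_i$ is at least $\epsilon$.

For any $H\in\mathcal H$, there is a set $S$ of $k$ indices with $H_{ii}\le k^{-1/2}$. For these indices,
$$\theta_i^TH\theta_i\le(b+1)^2k^{-1/2}<e^{-b^2/5}=\epsilon^{1/(80\delta^2)}.$$
It remains to show that no test of level $\epsilon$ has power $1-\epsilon$ at all the points $(1+\delta)\theta_i$, $i\in S$.

Let $a=(1+\delta)(b+1)$ and $x=a-b$, so that $1\le x\le\sqrt L/2$. Consider the truncated likelihood ratio
$$\Lambda=\frac1k\sum_{i\in S}e^{ay_i-a^2/2}\,\mathbf 1\{y_i\le b\}.$$
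Under the null its summands are independent, and $\mathbf E_0\Lambda=\bar\Phi(x)$. By Mills' inequalities, each summand is at most
$$2\bar\Phi(b)\,e^{b^2/2-x^2/2}\le\frac{4x}{b}\,\bar\Phi(x)\le8\delta\,\bar\Phi(x).$$
Hence $\operatorname{Var}_0\Lambda\le8\delta\,\bar\Phi(x)^2$, and $\Lambda\ge\bar\Phi(x)/2$ with null probability at least $3/4$.

If $\mathbf E_0\phi_*\le\epsilon\le1/4$, the average miss probability over $S$ is therefore at least
$$\mathbf E_0[(1-\phi_*)\Lambda]\ge\tfrac14\bar\Phi(\sqrt L/2)>\epsilon.\qquad∎$$

### A.8 Proof of Proposition 4.1

(i) Let $r=r(1-\alpha)$ and $\epsilon=\alpha/2$. Some test has advantage at least $\epsilon$ on all of $rT$. Averaging it over $\mathcal G$ gives an invariant test $\phi$ with the same property.

Put $\delta^2=2C_*\ln(1/\epsilon)/\ln(1/q)$. The assumption on $q$ ensures $\delta<1/2$, and $\eta=\sqrt q$. The matrix $H$ of Proposition 3.1 is invariant, so for every $u\in T$,
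$$(ru)^TH(ru)=r^2\langle H,\Sigma_u\rangle\le q<\eta.$$
Thus $\phi_*$ has both errors at most $\epsilon$ on $(1+\delta)rT$, and $r(\alpha)\le(1+\delta)r$.

(ii) If $\sigma\,r(1/2)^2\to0$, apply (i), using $r(1-\alpha)\le r(1/2)$.

Conversely, suppose $\sigma\,r(1/2)^2\ge4\eta$ along a subsequence, for some fixed $\eta\in(0,1]$. Apply Lemma 3.4(ii) with $H=\Sigma/\sigma$. At amplitude $r(1/2)/2$, it gives a test with advantage at least $\alpha=\eta^2/128$. Therefore
$$r(1-\alpha)\le r(1/2)/2\le r(\alpha)/2$$
along the subsequence, and the threshold is not sharp. ∎

### A.9 Proof of Proposition 4.2

Take the invariant test $\phi$ from Section A.8. Then $D$ is constant on the orbit $(r/\rho)T$. By Lemma 3.2, condition (4.1), $\rho^{-2}\le3/2$ and $j^j\le e^jj!$, this constant is at most
$$\sum_{j\ge1}\Big(e\,\epsilon\sqrt{3/400}\Big)^j\le\sum_{j\ge1}(\epsilon/4)^j<\epsilon/2.$$
Lemma 3.1 and (A.3) give (A.4) on the whole orbit. Steps 1° and 3° of Section A.5 then give $\operatorname{Risk}((1+\delta)r)\le2\epsilon=\alpha$. ∎
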